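\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hi}{\mathcal{H}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\title[Vortices and the Moore--Saffman limit]{On the breakdown and the rigidity of vortices at the Moore--Saffman limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the 2D incompressible Euler equations in a uniform straining flow. Moore and Saffman found in 1971 that a steady elliptical vortex exists only if the strain is at most $0.1501\ldots$ times its vorticity. We prove that this is the exact threshold for vortices of any shape and any nonnegative profile. Above it, every such vortex is torn apart completely. Slightly below it, the two ellipses are the only simply connected steady patches. The same results hold, with the sharp constant, in every hyperbolic linear flow.
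\end{abstract}
\maketitle

\section{Introduction}
This paper is about how much strain a planar vortex can withstand. Near a given vortex, the flow created by distant vorticity is linear to leading order. This leads to the 2D incompressible Euler equations with a linear background flow, whose vorticity form is
\begin{equation}\label{euler}
\begin{aligned}
&\omega_t+(u+\nabla^\perp H)\cdot\nabla\omega=0,\\
&u=\nabla^\perp N\omega,\qquad N\omega=\tfrac1{2\pi}\ln|\cdot|*\omega,\\
&\omega(0,x)=\omega_0(x).
\end{aligned}
\end{equation}
Here $\nabla^\perp=(-\partial_2,\partial_1)$ and $H$ is a quadratic form. We take the background flow to be hyperbolic, so that after a rotation of the axes
\[
H(x)=\tfrac12\left(\beta x_2^2-\alpha x_1^2\right),\qquad \alpha,\beta>0 .
\]
This flow has vorticity $\beta-\alpha$ and stretches at the rate $\Lambda=\sqrt{\alpha\beta}$. The case $\alpha=\beta=\Lambda$ is called pure strain.

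The theory of Yudovich (\cite{Yu}) is not affected by the Lipschitz field $\nabla^\perp H$. Each bounded, compactly supported $\omega_0$ gives a unique global solution $\omega(t)=\omega_0\circ X_t^{-1}$, where $X_t$ is the area-preserving flow of $u+\nabla^\perp H$. The background pulls the vortex apart, while the rotation of the vortex resists this. Moore and Saffman (\cite{MS71}, see also \cite{Sa}) found that in pure strain an elliptical patch of vorticity $\sigma$ can be steady only if $\Lambda\le0.1501\ldots\sigma$, and they proposed that a vortex breaks up in any stronger strain. This criterion is the basis of their tearing mechanism for mixing layers (\cite{MS75}). Its derivation, however, involves only ellipses, which leaves the following question.
\begin{itemize}
\item Is every vortex torn apart beyond the Moore--Saffman limit, or can a different shape or a different distribution of vorticity survive there?
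\end{itemize}

Kida (\cite{Ki}) solved \eqref{euler} for all elliptical patches, and beyond the limit these do elongate indefinitely. For other vortices, the information we know of is linear or numerical. The stability of the ellipses was studied in \cite{Dr}, steady patches that are not elliptical were computed in \cite{Ka}, and the erosion and breaking of distributed vortices were simulated in \cite{LDC}. Rigorous localization results such as \cite{MP} concern the opposite regime, where the vorticity is much larger than the strain. To our knowledge, even steady patches had not been excluded beyond the limit. We answer the question for all bounded, compactly supported vorticities of one sign.

\subsection{The Moore--Saffman ellipses and main results}
Let $\sigma>0$ and let $\D$ be a nonempty bounded open set. We call $\sigma\chi_\D$ a \emph{steady patch} if
\begin{equation}\label{steady}
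\sigma N\chi_\D+H\ \text{ is constant on }\partial\D .
\end{equation}
For a simply connected patch, this is the usual condition that the boundary be a streamline. We assume no regularity of $\partial\D$. Condition \eqref{steady} is invariant under dilations of $\D$. The ellipse
\[
E_\lambda=\left\{x_1^2/\lambda+\lambda x_2^2<1\right\}
\]
satisfies \eqref{steady} exactly when $\lambda>1$ and
\begin{equation}\label{S}
\sigma=S(\lambda):=\frac{\lambda+1}{\lambda-1}\left(\alpha\lambda+\frac\beta\lambda\right)
\end{equation}
(see the appendix). These ellipses and their dilates are the \emph{Moore--Saffman ellipses}. The function $S$ tends to $+\infty$ at both ends of $(1,\infty)$, and $\alpha\lambda+\beta/\lambda-\sigma\frac{\lambda-1}{\lambda+1}$ is strictly convex in $\lambda$. Hence $S$ has a unique minimum point $\lambda_*$ and takes each larger value exactly twice. We set
\[
\omega_*:=S(\lambda_*),\qquad E:=E_{\lambda_*},\qquad z(\theta):=\big(\lambda_*^{1/2}\cos\theta,\ \lambda_*^{-1/2}\sin\theta\big).
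\]
In pure strain, $\lambda_*=2.89\ldots$ and
\[
\frac{\Lambda}{\omega_*}=\frac12\Big(\frac{\sqrt5-1}{2}\Big)^{5/2}=0.1501\ldots .
\]

Rigidity is much better understood for uniformly rotating patches without strain; see \cite{Hs} for a recent account. A simply connected patch of unit vorticity whose angular velocity lies outside $(0,\frac12)$ is a disk (\cite{Fr,Hm,GPSY}). The moving planes and symmetrizations used there are adapted to radial solutions. The work closest to ours in method is that of Huang (\cite{Hu}), who proved that a simply connected rotating patch is a disk or an ellipse if it is close to the disk in area and its angular velocity is close to $\frac14$. The idea in \cite{Hu} is that closeness in area makes the stream functions close in $C^1$. The boundary is then a nondegenerate level curve, hence a graph, and bifurcation analysis identifies it with a member of the explicit family. We follow this plan at the turning point $E$ of the Moore--Saffman family, and begin with the statement for graphs.

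\begin{theorem}\label{local}
There is $\delta=\delta(\alpha,\beta)>0$ with the following property. Let $\sigma\chi_\D$ be a steady patch with $\D=\{rz(\theta):0\le r<R(\theta)\}$ and $R\in C(\T)$. If
\[
\|R-1\|_\infty\le\delta\qquad\text{and}\qquad|\sigma-\omega_*|\le\delta,
\]
then $\D$ is a Moore--Saffman ellipse.
\end{theorem}

In \cite{Hu}, closeness in area is a hypothesis. Here we derive it from the equation, by means of a sharp inequality for the second moments of the vorticity (Theorem \ref{moment}), which is the main new ingredient of the paper. The resulting rigidity is global.

\begin{theorem}\label{global}
There is $\delta=\delta(\alpha,\beta)>0$ such that every steady patch $\sigma\chi_\D$ with $0<\sigma\le\omega_*+\delta$ is a Moore--Saffman ellipse. Thus, up to dilation, there is no steady patch for $\sigma<\omega_*$, exactly one for $\sigma=\omega_*$, and exactly two for $\omega_*<\sigma\le\omega_*+\delta$.
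\end{theorem}

The same inequality governs the evolution. Call two points $a,b\in\supp\omega_0$ equivalent if $\sup_{t\ge0}|X_t(a)-X_t(b)|<\infty$. A \emph{core} is an equivalence class $F$ with $\int_F\omega_0>0$. In other words, it is a part of the vortex that stays together for all time.

\begin{theorem}\label{tearing}
Let $\omega_0\ge0$ be bounded and compactly supported.
\begin{itemize}
\item[1.] If $\omega_0<\omega_*$ almost everywhere, then there is no core. For almost every pair of points $a,b\in\{\omega_0>0\}$ we have
\[
\lim_{t\to\infty}e^{-\Lambda t}|X_t(a)-X_t(b)|\in(0,\infty),
\]
and $\|u(t)\|_{L^\infty(\R^2)}\to0$ as $t\to\infty$.
\item[2.] In general, let $F$ be a core on which $\omega_0\le\omega_*$. Let $\rho_t$ be the translate of $\omega(t)\chi_{X_t(F)}$ with center of vorticity at the origin. Then, as $t\to\infty$,
\[
\rho_t\to\omega_*\chi_{rE}\ \text{ in }L^1(\R^2),\qquad\text{where }\ \pi r^2\omega_*=\int_F\omega_0 .
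\]
\end{itemize}
\end{theorem}

\begin{remark}
The threshold is sharp, because $\omega_*\chi_E$ is steady. Part 1 excludes in particular all nonzero steady or time-periodic compactly supported solutions with $0\le\omega<\omega_*$. Nonpositive vorticity is reduced to our case by exchanging $x_1$ and $x_2$. We make no claim for vorticity that changes sign.
\end{remark}

\begin{remark}\label{shear}
The threshold is also sharp in the limiting case $\beta=0$ of an adverse shear, where $\omega_*=(3+2\sqrt2)\alpha$. If $\omega_0\ge0$ is compactly supported and $0<\|\omega_0\|_\infty<\omega_*$, then the moment of inertia of $\omega(t)$ about its center grows at least linearly in time. This weaker form of breakdown is proved at the end of Section 4.
\end{remark}

\subsection{Organization of the paper}
Section 2 contains the local analysis at the ellipse $E$ and the proof of Theorem \ref{local}. In Section 3 we prove the moment inequality, deduce that steady patches near the limit are close to $E$ in area, and upgrade this to obtain Theorem \ref{global}. Section 4 treats the evolution. The appendix contains two standard lemmas and the explicit computations for ellipses.

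\subsection{Notations}
\begin{itemize}
\item Rescaling time divides $\omega$, $\alpha$, $\beta$ and $\omega_*$ by a common factor. From now on we assume $\omega_*=1$.
\item $q:=(\lambda_*-1)/(\lambda_*+1)\in(0,1)$ and $\nu:=(1+q^2)/4$.
\item $\T=\R/2\pi\mathbb Z$. The area of a set $A$ is $|A|$, its characteristic function is $\chi_A$, and $A\triangle B$ is the symmetric difference.
\item $\Hi g(t):=\mathrm{p.v.}\int_\R\frac{g(t')}{t-t'}\,dt'$.
\item For a bounded, compactly supported $\rho\ge0$ and $j=1,2$,
\[
M:=\int\rho,\qquad I_j:=\int x_j^2\rho,\qquad
W_j:=\frac1{4\pi}\iint\frac{(x_j-y_j)^2}{|x-y|^2}\rho(x)\rho(y)\,dx\,dy .
\]
Note that $W_1+W_2=M^2/4\pi$ and, by symmetrization, $W_j=\int x_j(\partial_jN\rho)\,\rho$.
\end{itemize}

\section{Bifurcation analysis near the critical ellipse and the proof of Theorem \ref{local}}
Define, for $\lambda>0$,
\[
f(\lambda):=\alpha\lambda+\frac\beta\lambda-\frac{\lambda-1}{\lambda+1}.
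\]
Since $\omega_*=1$, this function is nonnegative and vanishes at $\lambda_*$. The equations $f(\lambda_*)=f'(\lambda_*)=0$ read
\begin{equation}\label{fold}
\alpha\lambda_*+\frac\beta{\lambda_*}=q,\qquad \alpha\lambda_*-\frac\beta{\lambda_*}=\frac{1-q^2}2 .
\end{equation}
We use the coordinates
\[
x(v,\theta):=\sqrt{1+2v}\;z(\theta),\qquad v\ge-\tfrac12,\quad\theta\in\T,
\]
in which $dx=dv\,d\theta$ and $E=\{v<0\}$. For a steady patch $\sigma\chi_\D$ we put $s=1/\sigma$ and define the stream function
\begin{equation}\label{Psi}
\Psi:=N\chi_\D+sH-c,
\end{equation}
where $c$ is chosen so that $\Psi=0$ on $\partial\D$. Let $\Psi_0$ be the stream function of $E$, for which $s=1$. All these functions belong to $C^1(\R^2)$. The linearization of \eqref{steady} at $E$ is
\[
\mathcal Lw(\theta):=\nu w(\theta)+\frac1{2\pi}\int_\T\ln|z(\theta)-z(\theta')|\,w(\theta')\,d\theta' .
\]

\begin{lemma}\label{ellipse}
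The following properties hold.
\begin{itemize}
\item[1.] $\Psi_0=\nu v$ on $\overline E$.
\item[2.] The origin is the only critical point of $\Psi_0$ in the set $\{\Psi_0\le0\}$.
\item[3.] $\mathcal L$ is an isomorphism of the Banach space
\[
Z:=\Big\{w\in C(\T):\int_\T w\,d\theta=\int_\T w\cos2\theta\,d\theta=0\Big\}.
\]
\end{itemize}
\end{lemma}
This lemma is proved in the appendix.

\begin{proof}[Proof of Theorem \ref{local}]
Take a sequence of steady patches $\D_j=\{v<V_j(\theta)\}$ with $V_j\to0$ in $C(\T)$ and $s_j\to1$. It suffices to show that $\D_j$ is a Moore--Saffman ellipse for large $j$. After dilations by factors tending to $1$, we may assume $|\D_j|=\pi$, that is, $\int_\T V_j=0$.

The ellipse $E_\lambda$ with $\lambda=\lambda_*e^\tau$ is the set $\{v<V^\tau(\theta)\}$, where
\[
1+2V^\tau=\frac1{\cosh\tau-\sinh\tau\cos2\theta},\qquad V^\tau=\frac\tau2\cos2\theta+O(\tau^2).
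\]
So for large $j$ there are $\tau_j\to0$ such that $\widetilde V_j:=V^{\tau_j}$ satisfies
\[
w_j:=V_j-\widetilde V_j\in Z .
\]
This ellipse is steady for $\tilde s_j=1/S(\lambda_*e^{\tau_j})\to1$. Let $\Psi_j$ and $\widetilde\Psi_j$ be the two stream functions, and put
\[
\varepsilon_j:=\|w_j\|_\infty+|s_j-\tilde s_j| .
\]
We will show that $\varepsilon_j=0$ for large $j$. Write $x_j(\theta)=x(V_j(\theta),\theta)$ and $\tilde x_j(\theta)=x(\widetilde V_j(\theta),\theta)$. The boundary conditions give
\begin{equation}\label{split}
0=\big[\Psi_j(x_j)-\Psi_j(\tilde x_j)\big]+(\Psi_j-\widetilde\Psi_j)(\tilde x_j).
\end{equation}
By Lemma \ref{Steiner}, $\nabla\Psi_j\to\nabla\Psi_0$ locally uniformly, and $\partial_v\Psi_0=\nu$ at $v=0$. Hence the bracket equals $(\nu+o(1))w_j$, uniformly in $\theta$. Up to an additive constant, the last term in \eqref{split} is
\[
\frac1{2\pi}\int_\T\int_{\widetilde V_j(\theta')}^{V_j(\theta')}\ln|\tilde x_j(\theta)-x(v',\theta')|\,dv'\,d\theta'+(s_j-\tilde s_j)H(\tilde x_j(\theta)).
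\]
For $|v|,|v'|\le\frac14$ we have
\[
C^{-1}|e^{i\theta}-e^{i\theta'}|\le|x(v,\theta)-x(v',\theta')|\le C .
\]
Together with uniform continuity away from $\theta=\theta'$, this gives
\[
\lim_{r\to0}\ \sup_\theta\int_\T\ \sup_{|v|,|v'|\le r}\left|\ln\frac{|x(v,\theta)-x(v',\theta')|}{|z(\theta)-z(\theta')|}\right|d\theta'=0 .
\]
Also, $H(z(\theta))=-\frac q4\cos2\theta+\text{const}$ by \eqref{fold}. Therefore \eqref{split} becomes
\[
\mathcal Lw_j-\frac q4(s_j-\tilde s_j)\cos2\theta=c_j+e_j(\theta),\qquad\|e_j\|_\infty\le o(1)\,\varepsilon_j,
\]
with constants $c_j$. Since $\mathcal Lw_j\in Z$, integration against $\cos2\theta$ yields $|s_j-\tilde s_j|\le o(1)\varepsilon_j$. Projecting onto $Z$ and using part 3 of Lemma \ref{ellipse}, we get $\|w_j\|_\infty\le o(1)\varepsilon_j$. Thus $\varepsilon_j=0$ for large $j$.
\end{proof}

\section{Quantitative estimates and the proof of Theorem \ref{global}}
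The central result of this section is the following inequality.

\begin{theorem}\label{moment}
Let $\rho$ be compactly supported, with $0\le\rho\le1$ and $M>0$. Then
\begin{equation}\label{main}
I_1\ge\frac{M^2}{4\pi}\,\frac{W_1}{W_2},\qquad I_2\ge\frac{M^2}{4\pi}\,\frac{W_2}{W_1}.
\end{equation}
\end{theorem}

For $\rho=\chi_{E_\lambda}$ we have $W_1/W_2=\lambda$, and both inequalities are equalities. So among all $\rho$ with given $W_1$ and $W_2$, one ellipse minimizes both second moments at once.

To prove this, we regard $W_1/W_2$ as the value at one point of a quantity defined on the upper half-plane. On the real axis the estimate becomes one-dimensional, and the maximum principle carries it to the interior.

All quantities in \eqref{main} are continuous under mollification, which preserves the bounds $0\le\rho\le1$. So we may assume $\rho\in C_c^\infty$. Let
\[
K(h):=\int\rho(x+h)\rho(x)\,dx,\qquad b(\xi):=\int_\R|h_1|\,K(h_1,\xi h_1)\,dh_1 .
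\]
The function $b$ is smooth, it is positive because $K(0)>0$, and $\int_\R b=M^2$. For $\im\tau>0$ define
\begin{equation}\label{G}
G(\tau):=\int_{\R^2}\frac{h_1}{h_2-\tau h_1}K(h)\,dh=\int_\R\frac{b(\xi)}{\xi-\tau}\,d\xi .
\end{equation}
This function is holomorphic and has positive imaginary part. By the Plemelj formula it extends continuously to the real axis, with $\im G(\xi)=\pi b(\xi)>0$.

\begin{lemma}\label{boundary}
For every real $\xi$ we have $|G(\xi)|^2\le4\pi I_1\im G(\xi)$.
\end{lemma}

\begin{proof}
Replacing $\rho(x)$ by $\rho(x_1,x_2+\xi x_1)$ replaces $G(\tau)$ by $G(\tau+\xi)$. It changes neither $I_1$ nor the bounds on $\rho$. Hence we may take $\xi=0$.

On the horizontal line at height $t$, define
\begin{align*}
g(t)&:=\int\rho(y,t)\,dy, & n(t)&:=\int y\,\rho(y,t)\,dy,\\
k(t)&:=\int(y-\bar y(t))^2\rho(y,t)\,dy, & d(t)&:=\iint|y-y'|\,\rho(y,t)\rho(y',t)\,dy\,dy',
\end{align*}
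where $\bar y=n/g$ if $g>0$ and $\bar y=0$ otherwise. Then
\begin{equation}\label{slices}
I_1=\int k\,dt+\int\bar y^2g\,dt,\qquad b(0)=\int d(t)\,dt .
\end{equation}
We claim that for each $t$,
\begin{equation}\label{oneD}
\tfrac13g^3\le d\le4k .
\end{equation}
Fix $t$ and let $Q(y)=\int_{-\infty}^y\rho(y',t)\,dy'$. Since $0\le Q'\le1$,
\[
d=2\int Q(g-Q)\,dy\ge2\int Q(g-Q)Q'\,dy=\tfrac13g^3 .
\]
Next, writing $|y-y'|=(y-y')\operatorname{sgn}(y-y')$ and using $\int(2Q-g)Q'=0$, we find
\[
d=2\int(y-\bar y)(2Q-g)Q'\,dy\le2k^{1/2}\Big(\int(2Q-g)^2Q'\,dy\Big)^{1/2}=2\sqrt{kg^3/3}\le2\sqrt{kd}.
\]
This proves \eqref{oneD}. Its second half gives
\begin{equation}\label{imag}
(\im G(0))^2=\pi^2b(0)^2\le4\pi^2b(0)\int k\,dt .
\end{equation}

We turn to the real part. By \eqref{G},
\[
\re G(i\varepsilon)=\int_{h_2>0}\frac{h_1h_2}{h_2^2+\varepsilon^2h_1^2}\big(K(h_1,h_2)-K(h_1,-h_2)\big)\,dh .
\]
As $K\in C_c^\infty$, the integrand is bounded uniformly in $\varepsilon$. Letting $\varepsilon\to0$, we obtain
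\begin{align*}
\re G(0)&=\lim_{\eta\to0}\int_{|h_2|>\eta}\frac{h_1}{h_2}K(h)\,dh\\
&=\lim_{\eta\to0}\iint_{|t-t'|>\eta}\frac{n(t)g(t')-g(t)n(t')}{t-t'}\,dt\,dt'=2\int\bar y\,g\,\Hi g\,dt .
\end{align*}
By Lemma \ref{Hilbert} and the first half of \eqref{oneD},
\[
\int g(\Hi g)^2\,dt=\frac{\pi^2}3\int g^3\,dt\le\pi^2b(0).
\]
The Cauchy--Schwarz inequality now yields
\begin{equation}\label{real}
(\re G(0))^2\le4\pi^2b(0)\int\bar y^2g\,dt .
\end{equation}
Adding \eqref{imag} and \eqref{real} and using \eqref{slices}, we get $|G(0)|^2\le4\pi^2b(0)I_1$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moment}]
Consider
\[
\Phi(\tau):=\im\Big(-\frac{M^2}{G(\tau)}-\tau\Big)=\frac{M^2\im G(\tau)}{|G(\tau)|^2}-\im\tau .
\]
It is harmonic in the upper half-plane and continuous up to the real axis. It is also nonnegative, which is a classical property of reciprocal Cauchy transforms. Indeed, by Cauchy--Schwarz,
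\[
|G(\tau)|^2\le M^2\int\frac{b(\xi)}{|\xi-\tau|^2}\,d\xi=M^2\,\frac{\im G(\tau)}{\im\tau}.
\]
By Lemma \ref{boundary}, $\Phi\ge M^2/(4\pi I_1)$ on the real axis. For $\varepsilon>0$, the harmonic function $\Phi+\varepsilon\ln|\tau+i|$ has the same lower bound there and tends to $+\infty$ at infinity. Applying the minimum principle and letting $\varepsilon\to0$, we conclude that $\Phi\ge M^2/(4\pi I_1)$ everywhere.

Finally, $\im G(i)=4\pi W_1$ by \eqref{G}. Therefore
\[
\frac{M^2}{4\pi I_1}\le\Phi(i)\le\frac{M^2}{\im G(i)}-1=\frac{W_1+W_2}{W_1}-1=\frac{W_2}{W_1}.
\]
This is the first inequality in \eqref{main}. The second follows by exchanging the coordinates.
\end{proof}

We now measure the balance between strain and self-induction by
\[
\J(\rho):=\alpha I_1+\beta I_2-(W_1-W_2),
\]
and the distance to the critical ellipse by
\[
\E(\rho):=\frac{I_1}{\lambda_*}+\lambda_*I_2-\frac{M^2}{2\pi}.
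\]
The functional $\J$ comes from the tensor virial method (\cite{Ch}). The use of a second moment to control an $L^1$ distance is standard for circular patches (\cite{SV}).

\begin{theorem}\label{coercive}
Let $\rho$ be as in Theorem \ref{moment}, and let $\pi r^2=M$. Then
\[
\J(\rho)\ge\frac\beta{\lambda_*}\,\E(\rho),\qquad \E(\rho)\ge\frac1{4\pi}\|\rho-\chi_{rE}\|_{L^1}^2 .
\]
\end{theorem}

\begin{proof}
Put $\lambda=W_1/W_2$ and $\mu=M^2/4\pi$, so that $W_1-W_2=\mu\frac{\lambda-1}{\lambda+1}$. By Theorem \ref{moment}, the numbers $\delta_1=I_1-\mu\lambda$ and $\delta_2=I_2-\mu/\lambda$ are nonnegative. We have
\begin{equation}\label{decomp}
\J=\alpha\delta_1+\beta\delta_2+\mu f(\lambda),\qquad
\E=\frac{\delta_1}{\lambda_*}+\lambda_*\delta_2+\mu\frac{(\lambda-\lambda_*)^2}{\lambda\lambda_*}.
\end{equation}
The function $f(\lambda)-\beta/\lambda$ is convex, so it lies above its tangent line at $\lambda_*$. Since $f(\lambda_*)=f'(\lambda_*)=0$, this says
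\[
f(\lambda)\ge\beta\Big(\frac1\lambda-\frac1{\lambda_*}+\frac{\lambda-\lambda_*}{\lambda_*^2}\Big)=\frac\beta{\lambda_*}\cdot\frac{(\lambda-\lambda_*)^2}{\lambda\lambda_*}.
\]
Moreover $\alpha\lambda_*>\beta/\lambda_*$ by \eqref{fold}. A termwise comparison in \eqref{decomp} proves the first inequality.

For the second, let $P=x_1^2/\lambda_*+\lambda_*x_2^2-r^2$. Since $\rho$ and $\chi_{rE}$ have the same integral and $0\le\rho\le1$,
\[
\E=\int P\,(\rho-\chi_{rE})=\int|P|\,|\rho-\chi_{rE}| .
\]
The set $\{|P|<t\}$ has area at most $2\pi t$. With $\ell=\|\rho-\chi_{rE}\|_{L^1}$, the layer cake formula gives $\E\ge\int_0^\infty(\ell-2\pi t)_+\,dt=\ell^2/4\pi$.
\end{proof}

We can now pass from closeness in area to closeness as graphs, following \cite{Hu}. One additional step is needed. In a straining flow the level set $\{\Psi_0=0\}$ has unbounded branches, and we must rule out other pieces of the patch near them.

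\begin{proof}[Proof of Theorem \ref{global}]
\emph{Step 1: closeness in area.} Let $\sigma\chi_\D$ be a steady patch, dilated so that $|\D|=\pi$, and let $\Psi$ be as in \eqref{Psi}. Since $\Psi$ vanishes on $\partial\D$, the function $p=\Psi\chi_\D$ is Lipschitz and compactly supported, and $\nabla p=\chi_\D\nabla\Psi$ almost everywhere. Therefore
\[
0=\int(x_1\partial_1p-x_2\partial_2p)=W_1-W_2-s(\alpha I_1+\beta I_2),
\]
where the moments are those of $\chi_\D$. By Theorem \ref{coercive},
\[
0\le\frac\beta{\lambda_*}\E(\chi_\D)\le\J(\chi_\D)=(1-s)(\alpha I_1+\beta I_2).
\]
In particular $s\le1$, that is, $\sigma\ge\omega_*$. By \eqref{fold} we also have $\alpha I_1+\beta I_2\le\E(\chi_\D)+\pi/2$. So if $1-s$ is small, then
\begin{equation}\label{area}
|\D\triangle E|^2\le4\pi\E(\chi_\D)\le C(1-s).
\end{equation}
It remains to consider a sequence of steady patches $\D_j$ of area $\pi$ with $s_j\le1$ and $s_j\to1$, and to show that $\D_j$ is a Moore--Saffman ellipse for large $j$.

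\emph{Step 2: closeness of the stream functions.} By \eqref{area} and Lemma \ref{Steiner}, $\nabla\Psi_j\to\nabla\Psi_0$ locally uniformly. Fix $x_0\in\partial E$. By \eqref{area}, any given disk centered at $x_0$ meets both $\D_j$ and its complement for large $j$, so it contains a zero of $\Psi_j$. Hence $\Psi_j(x_0)\to0=\Psi_0(x_0)$, and
\begin{equation}\label{C1}
\Psi_j\to\Psi_0\quad\text{in }C^1_{\rm loc}(\R^2).
\end{equation}

\emph{Step 3: the level curve is a graph.} By part 1 of Lemma \ref{ellipse}, there is $v_0\in(0,\frac14)$ such that $\partial_v\Psi_0\ge\nu/2$ for $|v|\le v_0$. For large $j$, \eqref{C1} shows that $\Psi_j<0$ on $\{v\le-v_0\}$, that $\Psi_j>0$ on $\{v=v_0\}$, and that $\partial_v\Psi_j>0$ in between. By the implicit function theorem, the component of $\{\Psi_j<0\}$ containing the origin is
\[
U_j=\{v<V_j(\theta)\},\qquad V_j\in C^1(\T).
\]
Since $v_0$ can be taken arbitrarily small, $\|V_j\|_\infty\to0$.

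\emph{Step 4: there are no other components.} By \eqref{fold} we have $\alpha<1$, so
\[
\Delta\Psi_j=1+s_j(\beta-\alpha)>0\quad\text{in }\D_j .
\]
The maximum principle gives $\Psi_j<0$ in $\D_j$. As $\Psi_j=0$ on $\partial\D_j$, each component of $\D_j$ is a component of $\{\Psi_j<0\}$.

Suppose that, along a subsequence, $\D_j$ has a component other than $U_j$. That component is bounded, so it contains a point $y_j$ with $\nabla\Psi_j(y_j)=0$ and $\Psi_j(y_j)<0$. By Lemma \ref{Steiner}, $s_j|\nabla H(y_j)|=|\nabla N\chi_{\D_j}(y_j)|\le1$, so the points $y_j$ are bounded. By \eqref{C1} and part 2 of Lemma \ref{ellipse}, $y_j\to0$. Then $y_j\in U_j$ for large $j$, which is a contradiction.

Thus $\D_j=U_j$ for large $j$, and Theorem \ref{local} applies. The number of solutions is read off from \eqref{S}.
\end{proof}

\section{Breakdown of vortices and the proof of Theorem \ref{tearing}}
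Write $\nabla^\perp H=Ax$, where $Ax=(-\beta x_2,-\alpha x_1)$. For any bounded, compactly supported $\rho\ge0$,
\begin{equation}\label{virial}
\int\nabla(x_1x_2)\cdot\big(Ax+\nabla^\perp N\rho\big)\,\rho=-\J(\rho).
\end{equation}
Theorem \ref{coercive} therefore makes the mixed moment $\int x_1x_2\,\omega$ monotone when $0\le\omega\le1$. Monotone moments have been used before to prove the spreading of vorticity, for instance in \cite{ISG}. However, a moment can grow because of a thin filament alone. To show that nothing survives, we apply \eqref{virial} to each core separately. The next lemma makes this possible.

\begin{lemma}\label{flow}
There are a continuous function $\Xi$ on $\supp\omega_0$, a vector $\mathbf v\ne0$ and a constant $C$ such that
\[
\big|X_t(a)-e^{\Lambda t}\,\Xi(a)\,\mathbf v\big|\le C\qquad\text{for all }t\ge0,\ a\in\supp\omega_0 .
\]
\end{lemma}

\begin{proof}
The $L^1$ and $L^\infty$ norms of $\omega$ are conserved, so $u$ is uniformly bounded by Lemma \ref{Steiner}. The linear forms $\ell_\pm(x)=\sqrt\alpha\,x_1\mp\sqrt\beta\,x_2$ satisfy $\ell_\pm(Ax)=\pm\Lambda\ell_\pm(x)$. Hence
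\[
\frac d{dt}\ell_\pm(X_t)=\pm\Lambda\ell_\pm(X_t)+\ell_\pm\big(u(t,X_t)\big).
\]
It follows that $\ell_-(X_t(a))$ and $\ell_+(X_t(a))-e^{\Lambda t}\Xi(a)$ are uniformly bounded, where
\[
\Xi(a):=\ell_+(a)+\int_0^\infty e^{-\Lambda t}\ell_+\big(u(t,X_t(a))\big)\,dt .
\]
Take $\mathbf v$ with $\ell_+(\mathbf v)=1$ and $\ell_-(\mathbf v)=0$.
\end{proof}

Thus the equivalence classes are the level sets of $\Xi$. The image of each class has diameter at most $2C$ at all times, and different classes separate exponentially.

\begin{proof}[Proof of Theorem \ref{tearing}]
We begin with part 2. Let $\omega_F(t)=\omega(t)\chi_{X_t(F)}$ and let $Y(t)$ be its center of vorticity, so that $\rho_t=\omega_F(t,Y(t)+\cdot)$. We have $0\le\rho_t\le1$ and $\int\rho_t=\pi r^2$. By Lemma \ref{flow}, there is a radius $L_0$ such that $B_{L_0}$ contains $rE$ and the supports of all the $\rho_t$.

\emph{Step 1: the core becomes isolated.} Let $\tilde\omega=\omega-\omega_F$ and $\tilde u=\nabla^\perp N\tilde\omega$. If $a\in\supp\omega_0\setminus F$, then $|X_t(a)-Y(t)|\to\infty$. By dominated convergence, for each fixed $L>L_0$,
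\[
\kappa_L(t):=\int_{B_L(Y(t))}\tilde\omega(t)\to0 .
\]
Applying Lemma \ref{Steiner} to the part of $\tilde\omega$ in this ball, we get
\[
\sup_{B_{L_0}(Y(t))}|\tilde u(t)|\le\Big(\frac{\|\omega_0\|_\infty\,\kappa_L(t)}\pi\Big)^{1/2}+\frac{\|\omega_0\|_{L^1}}{2\pi(L-L_0)} .
\]
Since $L$ is arbitrary, the left side tends to $0$ as $t\to\infty$. The velocity induced by $\omega_F$ does not move its center, so $Y'=AY+o(1)$. Thus the relative position $y=X_t(a)-Y(t)$ satisfies
\begin{equation}\label{relative}
y'=Ay+(\nabla^\perp N\rho_t)(y)+o(1),
\end{equation}
uniformly for $a\in F$.

\emph{Step 2: the mixed moment tends to zero.} Put $m(t)=\int x_1x_2\,\rho_t$, which is bounded. By \eqref{virial}, \eqref{relative} and Theorem \ref{coercive},
\begin{equation}\label{mprime}
m'=-\J(\rho_t)+o(1)\le-\frac\beta{\lambda_*}\E(\rho_t)+o(1).
\end{equation}
Since $\int_{rE}x_1x_2=0$, Theorem \ref{coercive} also gives $m^2\le L_0^4\|\rho_t-\chi_{rE}\|_{L^1}^2\le4\pi L_0^4\,\E(\rho_t)$. Hence $m'\le-cm^2+o(1)$ for some $c>0$.

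Fix $\varepsilon>0$. After some time, $m'\le-c\varepsilon^2/2$ whenever $|m|\ge\varepsilon$. From then on $m>-\varepsilon$, since otherwise $m$ would tend to $-\infty$. Moreover, $m$ falls below $\varepsilon$ in finite time and cannot rise above it again. Therefore $m(t)\to0$.

\emph{Step 3: convergence.} Integrating \eqref{mprime}, we obtain $\int_t^{t+1}\E(\rho_{t'})\,dt'\to0$. The function $t\mapsto\E(\rho_t)$ is nonnegative, and it is uniformly Lipschitz because $y$ and $y'$ are bounded in \eqref{relative}. So $\E(\rho_t)\to0$, and Theorem \ref{coercive} gives $\rho_t\to\chi_{rE}$ in $L^1$. This proves part 2.

Now assume that $\omega_0<1$ almost everywhere. If there were a core $F$, then
\[
\int\rho_t(1-\rho_t)=\int_F\omega_0(1-\omega_0)>0
\]
for all $t$, whereas part 2 shows that the left side tends to $0$. So there is no core, and every level set of $\Xi$ is a null set for the measure $\omega_0\,dx$. By Fubini's theorem, $\Xi(a)\ne\Xi(b)$ for almost every pair in $\{\omega_0>0\}$. The exponential separation follows from Lemma \ref{flow}. Finally, for each $L>0$,
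\[
\sup_x\Big(\int_{B_L(x)}\omega(t)\Big)^2\le\iint_{|X_t(a)-X_t(b)|\le2L}\omega_0(a)\omega_0(b)\,da\,db\to0 .
\]
Splitting the vorticity into its near and far parts as in Step 1, we conclude that $\|u(t)\|_\infty\to0$.
\end{proof}

\begin{proof}[Proof of Remark \ref{shear}]
Let $\sigma=\|\omega_0\|_\infty<\omega_*$, and let $\rho_t$ be the whole vorticity $\omega(t)$, translated so that its center is the origin. Then \eqref{relative} holds without an error term, so $m(t)=\int x_1x_2\rho_t$ satisfies $m'=-\J(\rho_t)$. Applying Theorem \ref{moment} to $\rho_t/\sigma$, we find
\[
\J(\rho_t)\ge\frac{M^2}{4\pi\sigma}\,\inf_{\lambda>0}\Big(\alpha\lambda-\sigma\frac{\lambda-1}{\lambda+1}\Big)=:c .
\]
The constant $c$ is positive because $\sigma<\min_{\lambda>1}S(\lambda)$. Hence $\int|x|^2\rho_t\ge-2m(t)\ge2ct-2m(0)$.
\end{proof}

\section{Appendix}
The first lemma is the Steiner-type estimate on which the method of \cite{Hu} rests.

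\begin{lemma}\label{Steiner}
If $g\in L^1\cap L^\infty(\R^2)$, then $\|\nabla Ng\|_\infty\le\big(\|g\|_{L^1}\|g\|_\infty/\pi\big)^{1/2}$.
\end{lemma}

\begin{proof}
For given norms, $\int|g(y)|\,|x-y|^{-1}dy$ is largest when $|g|=\|g\|_\infty\chi_{B_r(x)}$ with $\pi r^2\|g\|_\infty=\|g\|_{L^1}$. Its value is then $2\pi r\|g\|_\infty$.
\end{proof}

The second is a classical identity. It is familiar from free probability, where it gives the two expressions for the free Fisher information (\cite{Vo}).

\begin{lemma}\label{Hilbert}
If $g\in C_c^\infty(\R)$ is real, then $\int g(\Hi g)^2=\frac{\pi^2}3\int g^3$.
\end{lemma}

\begin{proof}
The function $\int\frac{g(t)}{\tau-t}dt$ is holomorphic in the upper half-plane, is $O(1/|\tau|)$ at infinity, and has boundary values $\Hi g-i\pi g$. Cauchy's theorem gives $\int(\Hi g-i\pi g)^3=0$. Take the imaginary part.
\end{proof}

\subsection{On the proof of Lemma \ref{ellipse}}
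We use the classical formulas for the potential of an ellipse (see \cite{Sa}). For every $\lambda>0$,
\begin{equation}\label{inside}
\nabla N\chi_{E_\lambda}=\frac{(x_1,\ \lambda x_2)}{1+\lambda}\quad\text{in }\overline{E_\lambda}.
\end{equation}
For $\lambda>1$ and $\zeta=x_1+ix_2$ outside $E_\lambda$,
\begin{equation}\label{outside}
(\partial_1-i\partial_2)N\chi_{E_\lambda}=\frac1{\zeta+\sqrt{\zeta^2-\lambda+1/\lambda}},
\end{equation}
where the square root behaves like $\zeta$ at infinity. By \eqref{inside}, the function $\sigma N\chi_{E_\lambda}+H$ is constant on $\partial E_\lambda$ if and only if
\[
\frac{\sigma\lambda}{1+\lambda}-\alpha\lambda=\frac\sigma{1+\lambda}+\frac\beta\lambda,
\]
which is \eqref{S}.

\begin{proof}[Verification of properties 1 and 2]
By \eqref{fold},
\begin{equation}\label{nu}
\frac{1+q}2-\alpha\lambda_*=\frac{1-q}2+\frac\beta{\lambda_*}=\nu .
\end{equation}
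Since $\frac{\lambda_*}{1+\lambda_*}=\frac{1+q}2$, formula \eqref{inside} gives
\[
\Psi_0=\frac\nu2\Big(\frac{x_1^2}{\lambda_*}+\lambda_*x_2^2-1\Big)=\nu v\quad\text{on }\overline E .
\]
In particular, the origin is the only critical point in $\overline E$.

Outside $E$, formula \eqref{outside} shows that $\partial_2N\chi_E$ has the sign of $x_2$, and so does $\partial_2H=\beta x_2$. Any other critical point therefore lies on the $x_1$-axis. For $x_1\ge\sqrt{\lambda_*}$,
\[
\partial_1\Psi_0(x_1,0)=\frac1{x_1+\sqrt{x_1^2-\lambda_*+1/\lambda_*}}-\alpha x_1 .
\]
This function is strictly decreasing, and it is positive at $x_1=\sqrt{\lambda_*}$. Hence $\Psi_0>0$ at its only zero. The half-axis $x_1\le-\sqrt{\lambda_*}$ is symmetric.
\end{proof}

\begin{proof}[Verification of property 3]
In complex notation, $z(\theta)$ is a constant multiple of $e^{i\theta}+qe^{-i\theta}$. Therefore
\begin{align*}
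\ln|z(\theta)-z(\theta')|&=\text{const}+\ln|e^{i\theta}-e^{i\theta'}|+\ln\big|1-qe^{-i(\theta+\theta')}\big|\\
&=\text{const}-\sum_{n\ge1}\frac{\cos n(\theta-\theta')+q^n\cos n(\theta+\theta')}n .
\end{align*}
So $\mathcal L$ is diagonal in the Fourier basis and maps $Z$ into $Z$. For $n\ge1$,
\[
\mathcal L\cos n\theta=\Big(\nu-\frac{1+q^n}{2n}\Big)\cos n\theta,\qquad
\mathcal L\sin n\theta=\Big(\nu-\frac{1-q^n}{2n}\Big)\sin n\theta .
\]
For $n=1$ the eigenvalues are $-\alpha\lambda_*$ and $\beta/\lambda_*$, by \eqref{nu}. For $n=2$ they are $0$ and $q^2/2$. For $n\ge3$ both are positive, since $\frac{1+q^n}{2n}<\frac{1+q^2}4$. Thus $\mathcal L$ is injective on $Z$. As $\mathcal L-\nu$ is compact on $C(\T)$, the Fredholm alternative shows that $\mathcal L$ is an isomorphism of $Z$.
\end{proof}

\end{document}
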